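\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\K{\mathbb K}
\def\A{\mathcal A}
\def\e{\varepsilon}
\def\ii{\mathrm i}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ord}{ord}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\par\noindent\textbf{Proof.} }{\hfill$\Box$\par\medskip}
\title{On the cyclicity of Hamiltonian polycycles with an arbitrary number of saddles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\noindent 2020 MSC: 34C07, 34C08, 34C05
\begin{abstract}
For every $k$ we bound the number of limit cycles born from a Hamiltonian
$k$-saddle cycle in an arbitrary one-parameter analytic deformation. The bound
is linear in the characteristic numbers of finitely many holonomies, which
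confirms a conjecture of Gavrilov. A second linear bound uses only the leading
term of the return map.
\end{abstract}
\tableofcontents

\section{Introduction}

Let $\Gamma_k$ be a polycycle with $k$ saddles which bounds a period annulus of
an analytic Hamiltonian foliation $df=0$ in the plane, and let
\begin{equation}\label{fol}
\mathcal F_\e:\quad df+\e\omega_\e=0,\qquad \e\in(\R,0),
\end{equation}
be an analytic deformation. We are interested in the cyclicity
$Cycl(\Gamma_k,\mathcal F_\e)$, the largest number of limit cycles which
converge to $\Gamma_k$ along a sequence $\e\to0$.

For $k=1$ the cyclicity is controlled by the first non-zero
Poincar\'e--Pontryagin function, by the work of Roussarie \cite{R86,R89}. For
$k=2$ there are ``alien'' limit cycles, which do not come from zeros of this
function \cite{CDR,DR}. Dumortier and Roussarie \cite{DR} obtained a bound,
quadratic in the order of the Abelian integral, when one connection stays
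unbroken. Gavrilov \cite{G11} treated all deformations of $\Gamma_2$, with a
bound which is a sum of characteristic numbers of holonomy maps; see also
\cite{G13,GI}. He conjectured that an expression of the same kind works for
every $k$ \cite[Section 2]{G11}.

For $k\ge3$ the general results known to us are of a different nature. Those of
Ilyashenko--Yakovenko \cite{IY} and Kaloshin \cite{Ka} concern generic
families. Mourtada's preprint \cite{Mo} asserts the finite cyclicity of
hyperbolic polycycles in analytic families, and the recent preprint \cite{OA}
asserts a non-effective uniform bound for polynomial fields of given degree.
These statements do not estimate the cyclicity by invariants of the
deformation, and we do not use them.

\emph{We prove Gavrilov's conjecture for all $k$ and all deformations
(\ref{fol}). We also show that the leading term of the return map alone gives a
linear bound.}

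The proof in \cite{G11} compares two Dulac maps by the argument principle, and
relies on the analyticity of the curve on which a single Dulac map is real. We
proceed differently, and look at the displacement map on every scale $\e^t$.
The scales form a tree. At each of its points the leading term is a polynomial
in logarithms with rational coefficients. A Wronskian argument bounds its degree
in the logarithms in terms of $k$ alone. (The topological bound for the length
of Poincar\'e--Pontryagin functions, the orbit depth, may be infinite
\cite{MNOP}.) The central step is Lemma~\ref{mainlemma}, which bounds the
degrees of the rational coefficients. It says that a pole of high order on any
scale forces a large characteristic number for one of boundedly many loops.
Rolle's theorem then counts the limit cycles.

Several tools are borrowed. Pfaffian equations for Dulac maps appear in
\cite{MR,IY}, and Wronskians are applied to sums of products in \cite{KPT}.
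The quasianalyticity argument is Ilyashenko's \cite{Il}; see \cite{Sp} for
coefficients with iterated logarithms. Branches of the logarithm on a valued
field, and slopes along a graph as a means of counting zeros, come from
$p$-adic integration \cite{Co,KRZ}.

\section{Description of the result}\label{description}

The function $f$ and the form $\omega_\e$ are real analytic near
$\Gamma_k\subset\{f=0\}$, and $\omega_\e$ is analytic in $\e$. The only
critical points of $f$ on $\Gamma_k$ are its vertices $p_1,\dots,p_k$, which
are distinct Morse saddles, numbered along the flow. The periodic orbits
$\gamma(x)\subset\{f=x\}$, $x>0$, tend to $\Gamma_k$ as $x\to0$. Let $\sigma_i$
be a cross-section to the connection arriving at $p_i$, and
$\sigma_{k+1}=\sigma_1$.

Let $P_\e$ be the return map on $\sigma_1$, and $h^\e_{\delta_i}$ the holonomy
along the loop $\delta_i$ vanishing at $p_i$, joined to $\sigma_1$ along
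$\gamma$. For $n\in\Z^k$ put
$$
h^\e_n=P_\e\circ(h^\e_{\delta_k})^{n_k}\circ\dots\circ(h^\e_{\delta_1})^{n_1}.
$$
This is the holonomy of the loop which follows $\gamma$ and makes $n_i$ turns
along $\delta_i$ at the $i$-th corner. The orientation of $\delta_i$ is fixed
in Section~\ref{expansion}. If $h_n^\e\not\equiv id$, then in the coordinate
$x=f|_{\sigma_1}$
$$
h^\e_n(x)=x+\e^{d_n}M_n(x)+O(\e^{d_n+1}),\qquad
M_n(x)\sim \mathrm{const}\cdot x^{\nu_n}(\log x)^{q_n}\quad(x\to0),
$$
with a non-zero constant, $d_n\ge1$ and $\nu_n\in\Z$.

\begin{definition}[\cite{G11}]
The integer $\nu(h^\e_n)=\nu_n$ is the \emph{characteristic number} of
$h_n^\e$. The same term is used for the other holonomies.
\end{definition}

We write $d=d_0$ and $\nu(P_\e)=\nu_0$. We assume $P_\e\not\equiv id$, since
otherwise there are no limit cycles. Gavrilov's theorem reads
\begin{equation}\label{gav}
Cycl(\Gamma_2,\mathcal F_\e)\le1+\nu(P_\e)+
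\max\{\nu(h^\e_{\delta_1}),\nu(h^\e_{\delta_2})\}+
\nu(h^\e_{\delta_1}\circ h^\e_{\delta_2}).
\end{equation}
His conjecture does not prescribe the loops or the coefficients for larger
$k$. We prove it in the form (\ref{bound1}).

\begin{theorem}\label{main}
For every $k\ge1$ there are explicit integers $N_k,C_k$, depending only on $k$,
with the following property. Let $\nu^*$ be the largest of the numbers $0$ and
$\nu(h^\e_n)$, where $0\le n_i\le N_k$ and $h^\e_n\not\equiv id$. Then
\begin{align}
Cycl(\Gamma_k,\mathcal F_\e)&\le C_k\,(1+\nu^*),\label{bound1}\\
Cycl(\Gamma_k,\mathcal F_\e)&\le C_k\,(d+\nu(P_\e)).\label{bound2}
\end{align}
The limit cycles may be counted with multiplicity.
\end{theorem}

There is no genericity assumption, and all connections may break.

\medskip\noindent\textbf{Example.} Suppose that the Abelian integral
$\int_{\gamma(x)}\omega_0$ has leading term $x^p$ or $x^p\log x$. Then $d=1$
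and
$$Cycl(\Gamma_k,\mathcal F_\e)\le C_k(p+1).$$
Thus the number of cycles, alien ones included, is at most linear in $p$. Even
for $k=2$ this does not follow from (\ref{gav}), whose right side is unbounded
for fixed $p$. In the same situation, with $k=2$ and one unbroken connection,
the bound of \cite{DR} as quoted in \cite{G11} is $2p-1+p(p-1)/2$.

\medskip
The linear growth in (\ref{bound1}) is optimal, and its coefficient must grow
at least exponentially with $k$. Indeed, in Appendix~\ref{B} we prove

\begin{theorem}\label{lower}
For every Hamiltonian $k$-saddle cycle and every $p\ge3$ there is a deformation
(\ref{fol}) such that $\nu(h^\e_n)=p$ for all $n\in\Z^k$, and
$$Cycl(\Gamma_k,\mathcal F_\e)\ge2^{\lfloor k/2\rfloor}(p-3)+3 .$$
\end{theorem}

Our $C_k$ is a tower of exponentials of height $O(k)$, so for $k=2$ the
coefficients in (\ref{gav}) remain much better. We do not treat deformations
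with several parameters, which for $k=2$ are covered in \cite[Appendix B]{G11}.

\section{The Dulac map}

\subsection{Asymptotic expansion}\label{expansion}

On $\sigma_i$ we use the coordinate $x_i$ equal to $f$ minus its value on the
stable separatrix of the $i$-th saddle of $\mathcal F_\e$. This shift does not
change $d_n$ or $M_n$. The transition to $\sigma_{i+1}$ is
$$x_{i+1}=T_i(x_i)=b_i(\e)+D_i(x_i),\qquad x_i>0,$$
where $b_i$ is analytic, $b_i(0)=0$, and the Dulac map $D_i$ is increasing,
tends to $0$ at $0$, and is the identity for $\e=0$. We omit the index $i$ for
the moment. The next statement is essentially Roussarie's expansion
\cite{R86,R89}. We prove the complex version that we need in Appendix~\ref{A}.

\begin{theorem}\label{dulac}
There are $\alpha\in\e\R\{\e\}$ and polynomials $q_m$, $m\ge1$, over $\R\{\e\}$
in $\chi=(e^{\alpha L}-1)/\alpha$ ($\chi=L$ if $\alpha=0$), with
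$q_1=\kappa(\e)e^{\alpha L}$, $\kappa(0)=1$, such that the following holds. For
every $N$ there is $\eta>0$ such that $D$ is holomorphic in $L=\log x$ and $\e$
on
$$
\mathcal U_N=\{\operatorname{Re}L<-1/\eta,\ \ |\e|(1+|\operatorname{Im}L|)<\eta\},
$$
and satisfies there
\begin{equation}\label{exp}
D=\sum_{m=1}^Nx^mq_m(L,\e)+O(|x|^{N+1/2}).
\end{equation}
Replacing $L$ by $L+2\pi\ii$ changes $D$ into $h\circ D$, where
$h(y)=y+O(\e y)$ is the holomorphic holonomy of the unstable separatrix.
\end{theorem}

The theorem applies to $D^{-1}$ too, by reversing time. We orient $\delta_i$ so
that $h^\e_n$ is obtained from $P_\e=T_k\circ\dots\circ T_1$ by replacing each
$\log x_i$ with $\log x_i+2\pi\ii n_i$.

We regard $\hat D(x,L)=\sum x^mq_m$ as an element of $\R[L][[x,\e]]$, with $L$
an independent variable. Since $D=id$ for $\e=0$,
\begin{align}
\hat D(x,L)&\in x+\e x\,\R[L][[x,\e]],\label{near}\\
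\hat D\big(x(1+y),L+\log(1+y)\big)-\hat D(x,L)&\in xy+\e xy\,\R[L][[x,y,\e]].\label{far}
\end{align}

\begin{lemma}\label{pfaff}
The Taylor coefficients of $D$ with respect to $\e$ belong to
$\R\{x\}[\log x]$. There are non-zero $A,B\in\R\{\e\}[[x]]$ and $e\in\{0,1\}$
such that
$$
\partial_L\hat D=e\,B(\hat D),\qquad
\hat D':=(\partial_x+x^{-1}\partial_L)\hat D=B(\hat D)/A(x).
$$
\end{lemma}
\begin{proof}
The coefficient of $\e^j$ in the iterate $h^m$ is a polynomial in $m$ of degree
at most $j$. So the coefficient of $\e^j$ in $D$ has unipotent monodromy, and
is a polynomial in $\log x$ with single-valued coefficients. By (\ref{exp})
these are holomorphic at $0$.

As $h\equiv id \bmod\e$, we have $h=\exp(2\pi\ii B\partial_y)$ with
$B\in\e y\,\C[[y,\e]]$. The series $\hat D(x,L+\tau)$ and
$\exp(\tau B\partial_y)(\hat D(x,L))$ have coefficients polynomial in $\tau$
and agree on $2\pi\ii\Z$. Hence they are equal, and
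$\partial_L\hat D=B(\hat D)$. Setting $L=0$ shows that $B\in\R\{\e\}[[y]]$.
Suppose $B\ne0$. The derivations $\partial_L$ and $'$ commute, so
$A=B(\hat D)/\hat D'$ is killed by $\partial_L$. Setting $L=0$ again gives
$A\in\R\{\e\}[[x]]$, and we take $e=1$. If $B=0$, we take instead $e=0$, $B=1$,
$A=1/\hat D'$.
\end{proof}

By the chain rule $M_n\in\C\{x\}[x^{-1},\log x]$, which justifies the
definition of $\nu_n$.

\subsection{Compositions of Dulac maps}

We shall apply Lemma~\ref{pfaff} in two different rings, so we state its
consequence abstractly. Consider an integral domain with two derivations
$\partial,\theta$, subfields $K_1,\dots,K_{k+1}$, and elements $y_i\in K_i$
with $\theta y_i$ invertible. One should think of $K_i$ as the functions of
$y_i$, of $\theta$ as the ordinary derivative, and of $\partial$ as the
derivative with respect to a logarithm. Assume that
\begin{itemize}
\item for each $\phi\in K_i$ there is $\phi'\in K_i$ with
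$\partial\phi=\phi'\partial y_i$ and $\theta\phi=\phi'\theta y_i$;
\item there are $A_i\in K_i^*$, $B_i\in K_{i+1}^*$ and $e_i\in\{0,1\}$ with
\begin{equation}\label{chain}
\theta y_{i+1}=B_i\,\theta y_i/A_i,\qquad
\partial y_{i+1}=B_i(\partial y_i/A_i+e_i).
\end{equation}
\end{itemize}
The derivation $\partial_i=\partial-(\partial y_i/\theta y_i)\theta$ kills
$K_i$. We say that the elements of $K_{k+1}^*$ have \emph{depth} $0$. An
element $F\neq0$ has depth $\le p+1$ if, for some $i$ and some $g\neq0$ of
depth $\le p$, the Wronskian $g\,\partial_iF-F\,\partial_ig$ is zero or has
depth $\le p$. Taking $g=F$ shows that depth $\le p$ implies depth $\le p+1$.
Put
$$
\ell_{k+1}(R)=0,\qquad \ell_i(R)=R+\ell_{i+1}\big((2k^2)^{2^R}\big),\qquad
\ell=\ell_1(2).
$$

\begin{lemma}\label{depth}
Every non-zero element of $K_1+K_{k+1}$ has depth $\le\ell$.
\end{lemma}
\begin{proof}
Call $\phi_i\phi_{i+1}\cdots\phi_{k+1}$, with $\phi_j\in K_j$, an $i$-product.
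We show by descending induction on $i$ that a non-zero sum $F$ of at most $R$
$i$-products has depth $\le\ell_i(R)$. This is clear for $i=k+1$.

We have $\partial_iy_i=0$ and $\partial_iy_{j+1}=B_j(\partial_iy_j/A_j+e_j)$.
Therefore $\partial_iy_j$, for $j>i$, is a sum of at most $k$
$(i+1)$-products. The point is that no element of $K_i$ occurs in it. So
$\partial_i$ sends an $(i+1)$-product to a sum of at most $k^2$ of them.

Suppose $F=\sum_{j=1}^r\phi_jF_j$, where $\phi_j\in K_i$, each $F_j$ is a sum
of at most $R'$ $(i+1)$-products, and $g=F_r\ne0$. Then
$$
g\,\partial_iF-F\,\partial_ig=\sum_{j<r}\phi_j\,(g\,\partial_iF_j-F_j\,\partial_ig)
$$
has the same form, with $(r-1,2k^2R'^2)$ in place of $(r,R')$. Starting from
$(R,1)$, we reach zero in at most $R$ steps, and $R'\le(2k^2)^{2^R}$
throughout. The induction hypothesis applies to every $g$ used.
\end{proof}

\subsection{Dependence on the parameter}

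We need a field of functions of $\e$ which is stable under Dulac maps. Write
$\e=e^{-\lambda}$. Let $\K$ be the ring of germs at infinity of holomorphic
functions on $|\arg\lambda|<3\pi/4$ which are definable in the structure
$\R_{\mathrm{an},\exp}$. This structure is o-minimal \cite{DM}, so definable
sets have finitely many connected components, each of them definable.

A non-zero $\kappa\in\K$ has therefore no zeros near infinity, and $\K$ is a
field. Its domain splits into finitely many connected definable pieces on which
$\operatorname{Im}\kappa$ is positive, negative or zero. Hence a continuous
$\arg\kappa$ is bounded and definable, and $\log\kappa\in\K$. The gradient
estimate for the bounded harmonic function $\arg\kappa$ gives
$(\log\kappa)'=O(1/\lambda)$ for $\operatorname{Re}\lambda\ge0$. So for large
$\lambda$ in this half-plane
\begin{equation}\label{slow}
|\lambda|^{-C}\le|\kappa(\lambda)|\le|\lambda|^C .
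\end{equation}

Let $\Omega=\{\zeta+\sqrt\zeta:\operatorname{Re}\zeta>0\}$. At infinity in
$\Omega$ we have $|\lambda|=O((\operatorname{Re}\lambda)^2)$, so
$|\kappa|=|\e|^{o(1)}$ by (\ref{slow}). Let $\A$ be the ring of germs at
infinity of holomorphic functions $g$ on $\Omega$ which have an asymptotic
series $\sum\kappa_j\e^j\in\K((\e))$, in the sense that
$g-\sum_{j\le N}\kappa_j\e^j=O(\e^{N+1/2})$ for all $N$.

The series is unique, and it determines $g$. Indeed, by the
Phragm\'en--Lindel\"of theorem, a bounded holomorphic function of $\zeta$ in a
right half-plane vanishes if it decays faster than every exponential on the
real axis. Thus $\A$ is a subfield of $\K((\e))$. We denote by $v$ the order in
$\e$. The germs which are real for real $\lambda$ form ordered subfields
$\K_\R$ and $\A_\R$, the order being given by the sign for small $\e>0$.

\begin{lemma}\label{stable}
Let $\xi\in\A_\R$, $\xi>0$, $v(\xi)\ge1$. The values at $\xi$ of $D$, $D^{-1}$
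and their derivatives belong to $\A_\R$. Their series are obtained by formal
substitution.
\end{lemma}
\begin{proof}
Elements of $\A$ of positive order can be substituted in convergent power
series. So $\log\xi\in\A_\R$, and $q_m(\log\xi,\e)\in\A_\R$. We have
$\log\xi=O(\lambda)$ and $\operatorname{Re}\log\xi\to-\infty$. For large
$\lambda\in\Omega$ the set $\mathcal U_N$ therefore contains all $(L,\e)$ with
$|L-\log\xi|\le1$. Apply (\ref{exp}) and Cauchy's estimates, for every $N$.
\end{proof}

The additive group of $\K$ is divisible. We can thus extend the real logarithm
of positive germs to a group homomorphism $\Log:\K^*\to\K$, which we fix. We
extend it to $\K((\e))^*$ by
$\Log(\kappa\e^j(1+y))=\Log\kappa-j\lambda+\log(1+y)$, where $v(y)>0$.

\section{The leading terms of the displacement map}

\subsection{Polynomials in logarithms}\label{rolle}

We first set up a way of counting zeros which tolerates small errors. Fix a
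sequence $\e\to0^+$, compact intervals $J_\e$, and positive functions $\mu$ on
$J_\e$ with $\sup\mu\to0$. Consider a differential ring whose elements define
real analytic functions on $J_\e$, each of them $O(\mu^{-\eta})$ for all
$\eta>0$. A family $F$ of real analytic functions \emph{approximates} an
element $G$ if for every $j\ge0$ we have $(F-G)^{(j)}=O(\mu^\eta)$ with some
$\eta>0$. Let $Z(G)$ be the supremum, over such $F$, of the upper limit of the
number of zeros of $F$ in $J_\e$, with multiplicity. For every unit $u$ of the
ring and every element $g$,
\begin{equation}\label{rules}
Z(u)=0,\qquad Z(uG)=Z(G),\qquad Z(G)\le Z(gG'-g'G)+Z(g)+1 .
\end{equation}
The first two rules hold because $|u|=\mu^{o(1)}$. For the third, note that
$gF'-g'F$ approximates $gG'-g'G$, and apply Rolle's theorem to $F/g$ between
the zeros of $g$. At a zero of $g$, the function $gF'-g'F$ vanishes at least to
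the same order as $F$.

Now let $w_1,\dots,w_r\in\K$ be distinct, $1\le r\le k$, and put
$$
\Pi=\prod(w-w_j),\qquad\mathcal G=\K[w,\Pi^{-1}][L_1,\dots,L_r],\qquad
L_j'=(w-w_j)^{-1}.
$$
An element $G=\sum R_\beta(w)L^\beta$ of $\mathcal G$ has a local expansion in
$\K[L]((y))$ at each of the \emph{directions}
$\rho\in\{w_1,\dots,w_r,\infty\}$. At $w_j$ we substitute
$$
w=w_j+y,\quad L_j=L,\quad
L_l=\Log(w_j-w_l)+\log\Big(1+\frac y{w_j-w_l}\Big)\quad(l\ne j).
$$
At $\infty$ we substitute $w=1/y$ and $L_l=L+\log(1-w_ly)$. Let $\ord_\rho G$
be the order of this expansion in $y$.

The \emph{height} $H(G)\ge0$ of $G\neq0$ is the largest order of a pole of a
coefficient $R_\beta$, the point $\infty$ included. We call $G$ \emph{regular}
if $\ord_\rho G=\min_\beta\ord_\rho R_\beta$ in every direction. A rational
function has as many zeros as poles, so a regular $G$ satisfies
\begin{equation}\label{regular}
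\sum_\rho\ord_\rho G\le0,\qquad\min_\rho\ord_\rho G=-H(G).
\end{equation}
For $\tau\in\Z^r$, let $G^\tau$ be obtained from $G$ by
$L_j\mapsto L_j+2\pi\ii\tau_j$. This does not change the $\K$-span of the
coefficients, nor therefore the height. Put
$$c_1=2^{(\ell+1)^k+1}(k+1),\qquad\delta=k(k+1)\ell .$$

\begin{lemma}\label{logpol}
Let $G\ne0$ have degree $\le\ell$ in each $L_j$, and height $H$.
\begin{enumerate}
\item[(i)] In every direction, $\ord_\rho G\le c_1(H+1)$.
\item[(ii)] Suppose that $G$ and the $w_j$ are defined over $\K_\R$, that
$w_j\le0$, and that $0<w=\e^{o(1)}$ uniformly on $J_\e$. Take $\mu=\e$ and
$L_j=\log(w-w_j)$. Then $Z(G)\le c_1(H+1)$.
\item[(iii)] The $\tau$ for which $G^\tau$ is not regular are zeros of a
non-zero polynomial over $\K$ of degree $\le\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
An element $F=\sum F_\beta L^\beta\in\K(w)[L_1,\dots,L_r]$ of total degree
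$m\ge1$ has $F'\ne0$. Otherwise its coefficients of degree $m$ are constant,
and for $|\beta|=m-1$
$$F_\beta'=-\sum_j(\beta_j+1)F_{\beta+\mathbf 1_j}/(w-w_j).$$
Since $F'_\beta$ has no residues, these constants vanish, a contradiction.

The coefficients of $G_0=\Pi^HG$ are polynomials of degree at most
$m_0=(k+1)H$. As long as $G_s\notin\K[w]$, let $R_s$ be the coefficient of its
lexicographically largest monomial in the $L_j$, and put
$$G_{s+1}=\Pi\,(R_sG_s'-R_s'G_s).$$
By the first paragraph $G_{s+1}\ne0$. Its largest monomial is smaller than that
of $G_s$, and its coefficients have degree at most $m_{s+1}=2m_s+k$. So the
sequence has at most $(\ell+1)^k$ terms, it ends with a non-zero polynomial in
$w$, and
$$\Sigma:=\sum_s(m_s+k)\le\tfrac12c_1(H+1).$$

We have $\ord_{w_j}G_{s+1}\ge\ord_{w_j}G_s$ and
$\ord_\infty G_{s+1}\ge\ord_\infty G_s-m_s-k$. Comparing with the last term
gives $\ord_{w_j}G\le\Sigma$ and $\ord_\infty G\le\Sigma+kH$, which proves (i).

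In (ii), the elements of $\mathcal G$ defined over $\K_\R$ are $O(\e^{-\eta})$
for all $\eta>0$, by (\ref{slow}). By (\ref{rules}) with $g=1$, a non-zero
polynomial of degree $m$ has $Z\le m$. Then (\ref{rules}) with $g=R_s$ gives
$Z(G)\le\Sigma$.

For (iii) fix $\rho$, let $m=\min_\beta\ord_\rho R_\beta$, and let $r_\beta$ be
the coefficient of $y^m$ in $R_\beta$. At $L=0$, the coefficient of $y^m$ in
the expansion of $G^\tau$ is $\sum r_\beta(\Lambda+2\pi\ii\tau)^\beta$, for a
fixed $\Lambda\in\K^r$. This is a non-zero polynomial in $\tau$ of degree at
most $k\ell$. Take the product over all $\rho$.
\end{proof}

\subsection{The tree of scales}

Fix $n\in\Z^k$ and consider the recursion
\begin{equation}\label{rec}
x_{i+1}=b_i+\hat D_i(x_i,\Log x_i+2\pi\ii n_i)\quad(1\le i\le k),\qquad
\Delta_n=x_{k+1}-x_1 .
\end{equation}
We shall run it in several rings of formal series. Each has a class of
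\emph{small} elements, which can be substituted in power series. Each non-zero
$x_i$, $i\le k$, will be the product of a constant in $\K^*$, a monomial, and a
factor $1+y$ with $y$ small. Its $\Log$ is defined additively from those of the
monomials, using the series $\log(1+y)$. A continuous homomorphism which
respects the logarithms of the monomials therefore sends solutions of
(\ref{rec}) to solutions.

First take $x_i\in\mathfrak m=\e\K[[\e]]$, with $x_{i+1}=b_i$ if $x_i=0$. Each
step $T$ of (\ref{rec}) satisfies
$$T(x)-T(x')\in(x-x')(1+\mathfrak m).$$
This follows from (\ref{far}) if $v(x-x')>v(x)$, and from (\ref{near})
otherwise. By the contraction principle $T$ is a bijection of $\mathfrak m$.
So for $1\le i\le k$ there is a unique initial value
$x_1=s_i(n)\in\mathfrak m$ for which $x_i=0$. In particular $s_1(n)=0$. The
solution $\xi_1,\dots,\xi_{k+1}$ starting at any $c\in\mathfrak m$ satisfies
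\begin{equation}\label{iso}
\xi_i\in(c-s_i(n))(1+\mathfrak m),\qquad 1\le i\le k .
\end{equation}

\begin{definition}
Identify the pairs $(c,t),(c',t)\in\mathfrak m\times[0,\infty)$ when
$v(c-c')\ge t$. The tree $\mathcal T_n$ is the union of the $k$ rays
$\{(s_i(n),t):t\ge0\}$. We call $t$ the level, the point of level $0$ the root,
and the branch points the vertices.
\end{definition}

There are at most $k-1$ vertices, and their levels are positive integers. A
single edge leaves the root. Lengths are measured by $t$.

Let $\mathbf b=(c,t)\in\mathcal T_n$ with $t>0$. Consider the indices $i$ with
$v(s_i(n)-c)\ge t$. Let $w_1,\dots,w_r$ be the distinct constant terms of the
series $(s_i(n)-c)/\e^t$, and let $S_j$ be the set of indices which give $w_j$.
The point $\mathbf b$ is a vertex exactly when $r\ge2$. We then call
$\{S_1,\dots,S_r\}$ its \emph{type}. Different vertices of $\mathcal T_n$ have
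different types. The directions $w_j$ correspond to the branches at $\mathbf b$
leading away from the root, and $\infty$ to the branch leading to it.

Let $\mathcal R$ be the ring of series $\sum\e^aG_a$ with $G_a\in\mathcal G$
and real exponents tending to $+\infty$. The small elements are those of
positive order in $\e$. Put $\Log\e^a=-a\lambda$ and $\Log(w-w_j)=L_j$, and
start (\ref{rec}) at $x_1=c+\e^tw$. By induction
\begin{equation}\label{shape}
x_i=\xi_i+\e^t(w+\text{small}).
\end{equation}
Indeed, if $i\in S_j$, then $x_i=\e^t(w-w_j)(1+\text{small})$ by (\ref{iso}),
and (\ref{near}) gives the next step. For the other $i$ we have
$x_i=\xi_i(1+\text{small})$, and we use (\ref{far}). If $\Delta_n\neq0$ in
$\mathcal R$, write
$$
\Delta_n=\e^{V_n(\mathbf b)}(G_{n,\mathbf b}+\text{small}),\qquad
G_{n,\mathbf b}\in\mathcal G\setminus\{0\}.
$$
By (\ref{near}), $V_n\ge1$. Another choice of $c$ amounts to a translation of
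$w$. It does not affect $V_n$, nor the orders, height and regularity of the
\emph{leading term} $G_{n,\mathbf b}$. The height and regularity of a vertex
are by definition those of its leading term.

\begin{lemma}\label{degree}
The degree of $G_{n,\mathbf b}$ in each $L_j$ is at most $\ell$.
\end{lemma}
\begin{proof}
Enlarge $\mathcal R$ by allowing coefficients in $\K(w)[L_1,\dots,L_r]$. If
$\phi\in\C[[x,\e]]$ is not zero, then by (\ref{shape}) the leading coefficient
of $\phi(x_i,\e)$ is that of $\phi(\xi_i+\e^tw,\e)$, a non-zero polynomial in
$w$. So the quotients of such elements form a field $K_i$. Take $y_i=x_i$,
$\partial=\partial/\partial L_j$, and let $\theta$ be the derivation $'$. We
have
$$
\theta\Log x_i=\theta x_i/x_i,\qquad
\partial\Log x_i=\partial x_i/x_i+\mathbf 1_{S_j}(i),
$$
so Lemma~\ref{pfaff} gives (\ref{chain}). By Lemma~\ref{depth}, $\Delta_n$ has
depth $\le\ell$.

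We claim that the leading coefficient $G$ of an element $F$ of depth $\le p$
has degree $\le p$ in $L_j$. This holds for $p=0$. Let $F$ have depth
$\le p+1$, let $g$ be as in the definition of depth, with leading coefficient
$\bar g$, and suppose that $\deg G>p\ge\deg\bar g$. Then
$\bar g\,\partial G-G\,\partial\bar g$ is not zero and has degree
$\deg G+\deg\bar g-1$. It is the leading coefficient of
$g\,\partial_iF-F\,\partial_ig$, because $\partial x_i/\theta x_i$ is small by
(\ref{shape}). Hence $\deg G-1\le p$.
\end{proof}

\begin{lemma}\label{edge}
If $h^\e_n\equiv id$, then $\Delta_n=0$ at all points of $\mathcal T_n$.
Otherwise $\Delta_n\neq0$ at all points, and $V_n$ is continuous. On each edge
it is concave and piecewise affine, with finitely many slopes, all integers.
Its outgoing slope at a vertex $\mathbf b$ in the direction $\rho$ is
$\ord_\rho G_{n,\mathbf b}$. At the root it has limit value $d_n$ and slope
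$\nu_n$.
\end{lemma}
\begin{proof}
Consider an edge $\{(c,t):t'<t<t''\}$, where $c$ is one of the $s_i(n)$ and
$t''\le\infty$. Let $\mathcal N$ be the ring of formal sums
$$
\sum q_{am}(L)\,\e^az^m,\qquad q_{am}\in\K[L],
$$
over those $(a,m)\in\Z^2$ for which $a+mt\ge0$ on $(t',t'')$. The small
elements are those with $q_{00}=0$, and $\Log z=L$. Start (\ref{rec}) at
$x_1=c+z$. By (\ref{iso}), for each $i\le k$ either $v(\xi_i)\ge t''$ and
$\xi_i/z$ is small, or $v(\xi_i)\le t'$ and $z/\xi_i$ is small. Using
(\ref{near}) in the first case and (\ref{far}) in the second, we get
inductively $x_i=\xi_i+z(1+\text{small})$. Hence
\begin{equation}\label{neck}
\Delta_n=\sum q_{am}(L)\,\e^az^m\in\mathcal N .
\end{equation}

For $t'<t<t''$, the substitution $z=\e^tw$, $L=L_1-t\lambda$ embeds
$\mathcal N$ in the ring $\mathcal R$ of the point $(c,t)$. Therefore
\begin{equation}\label{newton}
V_n(c,t)=\min_{q_{am}\ne0}(a+mt),\qquad
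G_{n,(c,t)}=\sum_{a+mt=V_n}q_{am}(L_1-t\lambda)\,w^m .
\end{equation}
The pairs $(a+mt',a+mt'')$, or $(a+mt',m)$ if $t''=\infty$, lie in
$\mathbb N^2$. A subset of $\mathbb N^2$ has finitely many minimal elements, so
finitely many terms suffice in the minimum.

Suppose $t'>0$. The substitution $z=\e^{t'}y$, $L\mapsto L-t'\lambda$ embeds
$\mathcal N$ in $\K[L]((y))[[\e]]$. In this ring we call an element small if
its term free of $\e$ has positive order in $y$. The image of (\ref{neck})
coincides with the local expansion at $w=0$ of the series $\Delta_n$ of the
vertex $(c,t')$, since both come from the solution of (\ref{rec}) with
$x_1=c+\e^{t'}y$. By Lemmas \ref{degree} and \ref{logpol}(i), a leading term
has non-zero local expansions. So $\Delta_n$ vanishes at the vertex if and only
if it vanishes on the edge. If it does not, the first formula in (\ref{newton})
holds at $t'$. Moreover $\ord_0G_{n,(c,t')}$ is the least $m$ which attains the
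minimum there, that is, the right derivative of $V_n$.

At a finite $t''$ the same argument applies, with $z=\e^{t''}/y$ and the
expansion at $\infty$. Finally, if $t'=0$, take $c=0$. Then (\ref{neck}),
ordered by powers of $\e$, is the Taylor series of $h^\e_n(z)-z$, whose
coefficients converge by Lemma~\ref{pfaff}. This gives the assertions about the
root. The rest follows because the tree is connected.
\end{proof}

\begin{lemma}\label{twist}
Let $h^\e_n\not\equiv id$, let $\mathbf b$ be a vertex of $\mathcal T_n$ of
type $\{S_1,\dots,S_r\}$, and let $n'=n+\sum\tau_j\mathbf 1_{S_j}$ with
$\tau\in\Z^r$. Then $\mathbf b$ is a vertex of $\mathcal T_{n'}$ of the same
type, $h^\e_{n'}\not\equiv id$, $V_{n'}(\mathbf b)=V_n(\mathbf b)$, and
$G_{n',\mathbf b}=G_{n,\mathbf b}^\tau$.
\end{lemma}
\begin{proof}
Write $\mathbf b=(c,t)$. Only steps with $v(\xi_i)\ge t$ are modified. By
(\ref{near}) and induction, the solutions starting at $c$ for $n$ and for $n'$
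agree modulo $\e^{t+1}$. By (\ref{iso}) the $w_j$ and $S_j$ are the same for
both. The automorphism $L_j\mapsto L_j+2\pi\ii\tau_j$ of $\mathcal R$ then
takes the solution of (\ref{rec}) for $n$ to the solution for $n'$.
\end{proof}

\subsection{Heights and characteristic numbers}

Put
$$
c_2=2k^kc_1,\qquad c_3=2\delta(k+1)^{2k},\qquad M=c_3^{k+1}(k+2)^k,\qquad
N_k=(k+2)M .
$$

\begin{lemma}\label{mainlemma}
Let $K\ge1$, and let $\mathbf b_0$ be a vertex of $\mathcal T_0$ of level $t_0$
and height at least $Kc_2^{k+2}$. Then there is $n\in\{0,\dots,N_k\}^k$ such
that $h^\e_n\not\equiv id$ and
$$\nu_n\ge K,\qquad d_n\le V_0(\mathbf b_0)-Kt_0 .$$
\end{lemma}

The idea is to follow a pole of high order through the tree until it reaches
the root. An irregular vertex may stop it, and then we change $n$. A counting
argument shows that this cannot keep happening.

\medskip
\begin{proof}
Suppose that no such $n$ exists, and put $E=V_0(\mathbf b_0)-Kt_0$. Only
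vectors $n$ with $h^\e_n\not\equiv id$ are considered. Call a vertex of
$\mathcal T_n$ \emph{admissible} if $V_n-Kt\le E$ there.

\smallskip\noindent\emph{Step 1. If $n\in[0,N_k]^k$ and $\mathcal T_n$ has a
regular admissible vertex of height $H\ge Kc_2$, then it has an irregular
admissible vertex of height at least $H/c_2$.}

By (\ref{regular}) and Lemma~\ref{edge}, we can leave the given vertex in a
direction in which $V_n$ has slope $-H$. Suppose that we enter an edge with
slope $\le-h<0$. By concavity the slope stays $\le-h$. The edge is finite,
because $V_n\ge1$. At its other end, the outgoing slope in the backward
direction is $\ge h$. If this end is a regular vertex, then by (\ref{regular})
one of the at most $k$ other directions has slope $\le-h/k$, and we continue
that way.

The walk never turns back, so it ends at the root or at an irregular vertex.
All along it the slope is $\le-H/k^k\le-K$, so $V_n-Kt$ does not increase. At
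the root we would get $\nu_n\ge K$ and $d_n\le E$, which was excluded. So the
walk ends at an irregular admissible vertex. By Lemma~\ref{logpol}(i) its
height $H'$ satisfies $c_1(H'+1)\ge H/k^k$. Hence $H'\ge2H/c_2-1\ge H/c_2$.

\smallskip\noindent\emph{Step 2. Counting.}
For $1\le j\le k+2$, let $X_j$ be the set of integer vectors $n\in[0,jM]^k$ for
which $\mathcal T_n$ has an irregular admissible vertex of height at least
$Kc_2^{k+2-j}$. We use the Schwartz--Zippel lemma \cite{Sc}: a non-zero
polynomial of degree $\le\delta$ has at most $\delta m^{r-1}$ zeros in a
product of $r$ sets of $m$ elements.

Consider a vertex of $\mathcal T_n$ of type $\{S_1,\dots,S_r\}$. Since
$M+1\ge2\delta$, Lemmas \ref{twist} and \ref{logpol}(iii) show that it becomes
regular for at least $\frac12(M+1)^r$ of the vectors
\begin{equation}\label{box}
n+\sum\tau_l\mathbf 1_{S_l},\qquad\tau\in\{0,\dots,M\}^r .
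\end{equation}
Its height and admissibility are unchanged. Applying this and Step 1 to
$\mathbf b_0$, we see that $X_1\ne\emptyset$.

Let $j\le k+1$. For each $n\in X_j$ choose a vertex as in the definition of
$X_j$. There are at most $(k+1)^k$ types. So the chosen vertices have a common
type $\{S_1,\dots,S_r\}$ on a subset $Y$ with $|Y|\ge|X_j|/(k+1)^k$. Take a
coset of the lattice $\bigoplus\Z\mathbf 1_{S_l}$ which meets $Y$.

A tree has at most one vertex of a given type. By Lemma~\ref{twist}, all points
of $Y$ in the coset therefore have the same chosen vertex, with leading terms
$G^\tau$ for a single $G$. These terms are irregular, and each $\tau_l$ takes
at most $jM+1$ values. So the coset contains at most $\delta(jM+1)^{r-1}$
points of $Y$. On the other hand, by (\ref{box}) and Step 1 it contains at
least $\frac12(M+1)^r$ points of $X_{j+1}$. Summing over the cosets,
$$
|X_{j+1}|\ge\frac{(M+1)^r}{2\delta(jM+1)^{r-1}}\,|Y|\ge\frac{M+1}{c_3}\,|X_j| .
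$$
Hence $|X_{k+2}|\ge(M+1)^{k+1}/c_3^{k+1}>(k+2)^k(M+1)^k$. This exceeds the
number of integer points in $[0,N_k]^k$, a contradiction.
\end{proof}

\section{Cyclicity of $k$-saddle cycles}

We now prove Theorem~\ref{main}. Replacing $\e$ by $-\e$ changes neither $d_n$
nor $\nu_n$, so we may suppose $\e>0$. Write $\nu=\nu(P_\e)$ and
$\Delta=P_\e-id$.

\subsection{The domain of the return map}

Put $D_i(0)=0$ and $\zeta_k=0$. For $i=k-1,\dots,1$, let $\zeta_i=0$ if
$b_i\ge\zeta_{i+1}$, and $\zeta_i=D_i^{-1}(\zeta_{i+1}-b_i)$ otherwise. Let
$c=\xi_1=\zeta_1$ and $\xi_{i+1}=T_i(\xi_i)$. By monotonicity
$\xi_i\ge\zeta_i\ge0$ for $i\le k$. By Lemma~\ref{stable} all these germs lie
in $\A_\R\cap\mathfrak m$, and $(\xi_i)$ is the solution of (\ref{rec}) for
$n=0$ starting at $c$. For the first $i$ with $\zeta_i=0$ we have $\xi_i=0$.
Thus $c=s_i(0)$, and the ray $\{(c,t)\}$ lies in $\mathcal T_0$. By
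(\ref{iso}), at each of its points the $w_j$ belong to $\K_\R$ and are $\le0$.
The leading terms are also defined over $\K_\R$.

A limit cycle close to $\Gamma_k$ has $x_i>0$ for all $i$, hence $x_i>\zeta_i$
by descending induction. So we have to count the small zeros $z>0$ of
$\Delta(c+z)$.

\subsection{The slopes}

Put $V(t)=V_0(c,t)$. Let $t_1<t_2<\dots$ be the levels of the vertices on the
ray, and $H_1,H_2,\dots$ their heights. As $V$ is concave on $[0,1]$, we have
$1\le V(1)\le d+\nu$. Set
$$c_4=c_1c_2^{k+2},\qquad S=c_4^k\min\{1+\nu^*,\ d+\nu\}.$$
We claim that
\begin{equation}\label{slopes}
c_1(H_j+1)\le S\ \text{ for all $j$, and all slopes of $V$ lie in }[-S,S].
\end{equation}

By Lemmas \ref{edge} and \ref{logpol}(i), the slopes are $\le c_1(H_j+1)$ on
the edge which begins at $t_j$, and $\ge-c_1(H_j+1)$ on the edge which ends
there. They are $\le\nu$ on the first edge, and $\ge0$ on the last. So the
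second assertion follows from the first.

Lemma~\ref{mainlemma} with $K=1+\nu^*$ gives $H_j<Kc_2^{k+2}$. These numbers
are integers, so $c_1(H_j+1)\le c_4(1+\nu^*)$.

Next put $K_j=c_4^{j-1}(d+\nu)$. We have $V(t_1)\le d+\nu t_1\le K_1t_1$.
Suppose that $V(t_j)\le K_jt_j$. Since always $d_n\ge1$,
Lemma~\ref{mainlemma} with $K=K_j$ gives $c_1(H_j+1)\le c_4K_j=K_{j+1}$. The
slopes on the next edge are then $\le K_{j+1}$, so
$V(t_{j+1})\le K_{j+1}t_{j+1}$. By induction (\ref{slopes}) follows.

\subsection{The zeros}

Take a sequence $\e\to0^+$ and, for each term, a list of zeros $z\to0^+$ of
$\Delta(c+z)$. The lists have a fixed finite length, and a zero may be repeated
up to its multiplicity. After passing to a subsequence, each entry has an
\emph{exponent}
$$t=\lim\frac{\log z}{\log\e}\in[0,\infty].$$
Whenever we apply Section~\ref{rolle} to a group of entries, $J_\e$ is their
convex hull in the variable being used.

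\medskip\noindent\emph{Exponent $0$.} By Theorem~\ref{dulac} and the Schwarz
lemma, $T_i(x)-x=O(\e)$ for small complex $\e$ and small $x$ with $|\arg x|<1$.
So for small $x>0$ the function $\Delta(x)$ is holomorphic and uniformly
bounded in the disc $|\e|<x^2$. Hence
$$\Delta(x)=\e^dM_0(x)+O\big((\e/x^2)^{d+1}\big),\qquad|\e|<x^2/2 .$$
At $x=c+z=\e^{o(1)}$ we have $|M_0(x)|=\e^{o(1)}$. There are therefore no zeros
of exponent $0$.

\medskip\noindent\emph{Finite positive exponents.} Let $z=\e^tw$, with
$|w|=\e^{o(1)}$ uniformly and $|\arg w|<1$. Since $w_j\le0$, every element of
$\mathcal G$ is $O(\e^{-\eta})$ for all $\eta>0$. The series
$x_i\in\mathcal R$ are asymptotic expansions of the actual coordinates $x_i$.
Indeed, suppose this holds for some $i\le k$. Then $x_i$ equals $\e^t(w-w_j)$
or $\xi_i>0$, up to a factor $1+O(\e^\eta)$. So $\Log x_i$ is an asymptotic
expansion of the principal logarithm of $x_i$, and (\ref{exp}), taken for all
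$N$, gives the assertion for $i+1$. By Cauchy's estimates, $\e^{-V(t)}\Delta$
approximates $G_{0,(c,t)}$. The same induction shows that (\ref{neck}) is an
asymptotic expansion, uniformly when $\log|z|/\log\e$ stays in a compact
subinterval of an open edge and $|\arg z|<1$. There are three cases.
\begin{itemize}
\item At a vertex $t_j$ there are at most $S$ zeros, by Lemmas \ref{degree} and
\ref{logpol}(ii) and by (\ref{slopes}).
\item Suppose that at a point inside an edge the slope drops by $j\ge1$. By
(\ref{newton}), the leading term is a power of $w$ times an element of height
$\le j$. This point carries at most $c_1(j+1)\le2c_1j$ zeros. The total for one
edge is at most $4c_1S$.
\item On an open interval where $V(t)=a+mt$, the function $\e^{-a}z^{-m}\Delta$
of $L=\log z$ approximates the polynomial $q_{am}(L)$, of degree $\le\ell$. It
has at most $\ell$ zeros. An edge has at most $2S+1$ maximal intervals of this
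kind.
\end{itemize}

\noindent\emph{Exponent $\infty$.} Now $\e=z^{o(1)}$, and $\e\log z$ need not
be small. We expand in $z$ rather than in $\e$. Let $\mathcal E$ be the
integral domain of finite sums
$$
\sum\kappa\,\tau^je^{\beta\tau},\qquad\kappa\in\A_\R,\quad
\beta\in\A_\R\cap\mathfrak m .
$$
At $\tau=\log z$ its elements are $O(z^{-\eta})$ for all $\eta>0$. So
(\ref{rules}) applies, with the variable $\tau$ and $\mu=z$.

The differences $y_i=x_i-\xi_i$ have expansions in $\mathcal E[[z]]$ of the
form
\begin{equation}\label{deep}
y_i=\kappa_ie^{\beta_i\tau}z(1+u_i),\qquad
u_i\in z\mathcal E[[z]],\quad \kappa_i-1,\ \beta_i\in\A_\R\cap\mathfrak m .
\end{equation}
We start from $y_1=z$. If $\xi_i>0$, we substitute $y_i$ in the Taylor series
of $T_i$ at $\xi_i$, whose coefficients lie in $\A_\R$ by Lemma~\ref{stable}.
If $\xi_i=0$, we put $y_{i+1}=\sum y_i^mq_m(\Lambda_i,\e)$, where
$$\Lambda_i=\log\kappa_i+(1+\beta_i)\tau+\log(1+u_i).$$
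This makes sense because $q_m$ is a polynomial in $L$ and $e^{\alpha L}$ over
$\A_\R$. Both operations preserve the form (\ref{deep}). The expansions are
asymptotic for $|\arg z|<1$. In the first case this follows from Taylor's
formula in the disc of radius $\xi_i/2=|z|^{o(1)}$, and in the second from
(\ref{exp}).

The resulting series for $\Delta=y_{k+1}-y_1+\xi_{k+1}-\xi_1$ is not zero. To
see this, write $V(t)=a+mt$ for large $t$. For all but finitely many $t$ we
have $q_{am}(-t\lambda)\ne0$. So for large fixed $t$ and small $\e$ we have
$|\Delta(c+z)|\ge z^{m+1}$ at $z=\e^t$. Letting $t\to\infty$ slowly, we get a
sequence of exponent $\infty$ on which this inequality holds. A zero series
would give $\Delta=O(z^{m+2})$ on that sequence.

Let $Q(\tau)z^m$ be the first term of the series. Then $z^{-m}\Delta$
approximates $Q$, and it remains to bound $Z(Q)$. In $\mathcal E((z))$ take
$$
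K_i=\A_\R((y_i)),\qquad\partial=\partial_\tau,\qquad
\theta=z\partial_z+\partial_\tau .
$$
If $\xi_i>0$, then (\ref{chain}) holds with $e_i=0$ and $B_i=1$, by the chain
rule. If $\xi_i=0$, it follows from Lemma~\ref{pfaff}, since
$\theta\Lambda_i=\theta y_i/y_i$ and $\partial\Lambda_i=\partial y_i/y_i+1$.
Hence $\Delta$ has depth $\le\ell$.

We claim that $Z(Q)\le2^p-1$ for every element $F=Qz^m+\cdots$ of depth
$\le p$. For $p=0$, the coefficient $Q$ is a unit. Let $F$ have depth
$\le p+1$, and let $i$ and $g=\bar gz^{m'}+\cdots$ be as in the definition of
depth. By (\ref{deep}),
$$\partial_iF=(1+\beta_i)^{-1}(Q'-m\beta_iQ)\,z^m+\cdots .$$
So the coefficient of $z^{m+m'}$ in $g\,\partial_iF-F\,\partial_ig$ is a unit
times
$$W=\tilde gQ'-\tilde g'Q,\qquad\tilde g=\bar g\,e^{(m-m')\beta_i\tau}.$$
If $W=0$, then $Q\in\A_\R^*\,\tilde g$ and $Z(Q)=Z(\bar g)$. Otherwise
(\ref{rules}) and the induction hypothesis give $Z(Q)\le2(2^p-1)+1$. This
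proves the claim. There are thus fewer than $2^\ell$ zeros of exponent
$\infty$.

\medskip
Altogether the list has at most
$$(k-1)S+k\big(4c_1S+\ell(2S+1)\big)+2^\ell\le9kc_1S$$
entries. Both bounds of Theorem~\ref{main} follow, with $C_k=9kc_1c_4^k$.
\hfill$\Box$

\appendix
\section{Proof of Theorem \ref{dulac}}\label{A}

We follow the classical argument; compare \cite{R89} and
\cite[Appendix A]{G11}. By the Morse lemma and the analytic dependence of the
separatrices on $\e$, there are coordinates $X,Y$ near the saddle, analytic in
$\e$, in which the foliation is generated by
$$X\partial_X-Y(1-\e R(X,Y,\e))\partial_Y .$$
Put $U=XY$. Finitely many substitutions $Y\mapsto Ye^{\e U^j(a(X)+b(Y))}$
remove from $R$ the terms $U^jX^m$ and $U^jY^m$ with $j<N$, $m\ge1$. They are
analytic in all variables, since the divisors $m(1+O(\e))$ involved stay away
from zero. We obtain Dulac's normal form
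\begin{equation}\label{normal}
\frac{dU}{d\log X}=\e U\Big(\sum_{j<N}r_j(\e)U^j+U^NR_N(X,Y,\e)\Big).
\end{equation}
After a rescaling it is valid for $|X|,|Y|\le3$.

Start at $(X_0,1)$, with $L_0=\log X_0$. Move $\log X$ vertically to
$\operatorname{Re}L_0$, and then horizontally to $0$. We have
$|d\log U|\le C|\e|\,|d\log X|$. If $|\e|(1+|\operatorname{Im}L_0|)$ is small,
then $|Y|\le2$ on the first segment, and $|Y|$ decreases on the second. So the
solution exists along the whole path, and $|U|\le|X_0|e^{C|\e L_0|}$. By
Gronwall's inequality, dropping $R_N$ changes its final value by
$O(|X_0|^{N+1}e^{C|\e L_0|})$. Here and below $C$ may depend on $N$.

Without $R_N$, the final value is $\Phi(X_0,L_0)$, the flow of
$-\e\sum r_jU^{j+1}\partial_U$ at time $L_0$. Put $\alpha=-\e r_0$ and
$U=e^{\alpha L}\tilde U$, where $L$ is the time. The equation of this flow
becomes
$$
\frac{d\tilde U}{d\chi}=-\e\sum_{1\le j<N}r_j(1+\alpha\chi)^{j-1}\tilde U^{j+1}.
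$$
Hence the Taylor coefficients of $\Phi$ in $X_0$ are polynomials in $\chi(L_0)$
over $\R\{\e\}$. The first one is $e^{\alpha L_0}$.

The map $D$ is the local transition composed with two analytic maps fixing the
origin. Write the inner one as $X_0=xg(x,\e)$, with $g(0,0)>0$. Then
$L_0=L+\log g$ and $\chi(L_0)=g^\alpha\chi(L)+\chi(\log g)$. So the composition
of $\Phi$ with these two maps has Taylor coefficients $q_m$ in $x$ of the
required form. As a function of independent variables $x,L$, it is holomorphic
and bounded for $|x|<e^{-C|\e L|}/C$. Its Taylor remainder is therefore also
$O(|x|^{N+1}e^{C|\e L|})$. For small $\eta$ we have $e^{C|\e L|}\le2|x|^{-1/4}$
on $\mathcal U_N$, which proves (\ref{exp}). The $q_m$ do not depend on $N$,
since their Taylor coefficients in $\e$ are polynomials in $L$ which
(\ref{exp}) determines.

Finally, the path from $L_0+2\pi\ii$ to $0$ can be deformed into the translate
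by $2\pi\ii$ of the original path, followed by the segment from $2\pi\ii$ to
$0$. This segment contributes the holonomy $h$. \hfill$\Box$

\section{Proof of Theorem \ref{lower}}\label{B}

\subsection{A function with many zeros}

We claim that for all $r\ge0$ and $p\ge3$ there is a function
$$
I(z,\e)=A(z,\e)+\sum_{j=1}^rB_j(z,\e)\log\frac{z+\e^{t_j}}{z+2\e^{t_j}},
$$
with distinct positive integers $t_j$ and $A,B_j\in\R\{\e\}[z]$, such that
\begin{itemize}
\item $A$ is monic of degree $p$, and $A(z,0)=z^p$;
\item $B_j$ is divisible by $\e(z+\e^{t_j})(z+2\e^{t_j})$;
\item for small $\e>0$, the signs of $I$ alternate at $2^r(p-3)+4$ test points
of the form $z=\kappa\e^t$ with $\kappa>0$, $t\ge1$, and $|I|\ge\e^C$ there.
\end{itemize}
For $r=0$ take $I=\prod_{j=1}^p(z-j\e)$.

For the induction step, let $\mathcal W$ be the space of functions
$a(w)+b(w)\log\frac{w+1}{w+2}$, where $a,b$ are real polynomials of degree $<p$
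and $b(-1)=b(-2)=0$. Its dimension is $2p-2$. The $p$-th derivative of an
element is $R(w)/((w+1)(w+2))^{p-1}$, with $R$ a polynomial, and is
$O(w^{-p-1})$ at infinity. Hence $\deg R\le p-3$, and a non-zero element
vanishes at $0$ to order at most $2p-3$. So $\mathcal W$ maps isomorphically
onto $\R\{w\}/(w^{2p-2})$.

Let $\tilde I$, with polynomial part $\tilde A$, be the function for
$(r-1,2p-3)$. By Weierstrass division by $w\tilde A(w,\e)$ and the isomorphism
above, there is $G\in w^p+\mathcal W\otimes\R\{\e\}$ with
$G\equiv\tilde A\bmod w\tilde A$ in $\R\{w,\e\}$. Thus $G=u\tilde A$ with
$u(0,0)=1$. Let $\tilde u$ be a Taylor polynomial of $u$ in $(w,\e)$ of high
degree. Then
$$F=G+\tilde u(\tilde I-\tilde A)=\tilde u\tilde I+(u-\tilde u)\tilde A$$
equals $(1+o(1))\tilde I$ at the test points of $\tilde I$. For a large integer
$m$, the function $I(z,\e)=\e^pF(z/\e,\e^m)$ has all three properties for
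$(r,p)$.

\subsection{The deformation}

Take $r=\lfloor k/2\rfloor$. Choose an analytic deformation $f_\e$ of $f$ whose
critical values $z_i(\e)$ at the points $p_i$ are the numbers $-\e^{t_j}$ and
$-2\e^{t_j}$, together with $0$ if $k$ is odd. Let $\gamma_\e(z)$, $z>0$, be
its ovals. By the Morse lemma with parameters, for an analytic one-form $\psi$
$$
\int_{\gamma_\e(z)}\psi=a_0(z,\e)+\sum_{i=1}^ka_i(z,\e)(z-z_i)\log(z-z_i),
$$
with analytic $a_i$. Here $a_0(0,0)=\int_{\Gamma_k}\psi$, and $a_i(0,0)$ is a
non-zero multiple of $d\psi(p_i)$. By Stokes' formula these $k+1$ functionals
are independent on polynomial forms. Choose $\psi_0,\dots,\psi_k$ dual to them.
Solving a linear system with invertible analytic matrix, we find analytic $g_j$
such that the form $\Psi_\e=\sum g_j(f_\e,\e)\psi_j$ has integral $I(z,\e)$.

Consider the foliation $df_\e+\mu\Psi_\e=0$. At the test points and between
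them, the oval has period $O(|\log\e|)$. By Gronwall's inequality the
displacement there is $-\mu I+O(\mu^2\e^{-C'})$ for $|\mu|<\e^{C'}$, with a
fixed $C'$. Put $\mu=\e^d$ with $d$ large. We obtain a deformation (\ref{fol})
whose displacement alternates in sign at the test points. So it has at least
$2^r(p-3)+3$ limit cycles tending to $\Gamma_k$. Since $B_j(z,0)=0$, every
branch of $I$ equals $z^p$ at $\e=0$. Therefore
$h^\e_n(z)=z-\e^dz^p+O(\e^{d+1})$ for all $n$. \hfill$\Box$

\end{document}
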